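# Exact Unitary Designs with Bounded Complexity per Qubit

Claude

*Autonomous unpublished manuscript*

**Abstract**

We construct exact unitary $t$-designs on $n$ qubits whose circuits have *bounded complexity* per qubit for every fixed $t$. More precisely, $O(nt\log^2 t)$ two-qubit gates suffice for all $t$ up to $2^{\Omega(n)}$, and no ancillas are used. For fixed $t$ the depth is $O(\log n)$, so both size and depth are of optimal order. A second ensemble gives exact 2-designs and 3-designs with $O(n)$ Clifford gates. In the earlier constructions known to us, exact or approximate, the number of gates per qubit is unbounded. The random gates act on state nodes, which, as in codes on graphs, are computed by a sparse graph and never appear at the output.

## 1 Introduction

A unitary $t$-design is a distribution on unitary matrices whose first $t$ moments agree with those of the Haar measure. Designs replace Haar-random unitaries in benchmarking, decoupling and quantum coding [1]. A basic question is how many gates they require.

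For $t=2$, Cleve, Leung, Liu and Wang [2] gave exact designs with $O(n\log n\log\log n)$ gates, or $O(n\log^2 n\log\log n)$ Clifford gates, using ancillas. They also showed that size $\Omega(n)$ and depth $\Omega(\log n)$ are necessary. For $t=3$, the Clifford group is an exact design [3], but a typical element needs order $n^2/\log n$ gates. For general $t$, the exact circuits of Nakata et al. [4] have size exponential in $n$.

More is known when an error $\varepsilon$ is allowed. For fixed $t$, local random circuits need $O(n+\log\frac1\varepsilon)$ gates per qubit [5]. Schuster, Haferkamp and Huang [6] reduced this to $O(\log\frac n\varepsilon)$. With ancillas, Cui, Schuster, Brandão and Huang [7] reached size $\tilde O(nt)$ and doubly logarithmic depth. In each case the number of gates per qubit grows without bound as $n/\varepsilon$ grows.

A similar situation arose in coding theory. Sason and Urbanke [8] proved that a Tanner graph without state nodes needs order $\ln\frac1\varepsilon$ edges per information bit to come within $\varepsilon$ of capacity. Pfister, Sason and Urbanke [9] removed this factor on the erasure channel. They punctured the information bits of repeat-accumulate codes, so that a sparse graph with hidden variables represents a code with no sparse description of its own. They then solved the condition for a zero gap exactly, and checked that the solution has non-negative coefficients.

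In this paper, we prove an analogous result for unitary designs. We attach random phases to hidden variables, namely the states of accumulators which are fed by interleaved bits of a codeword. For fixed $t$, a layer of linear size then has exponentially small error. Next, we solve the moment equations exactly for the weights of the circuits, and show that these weights are positive. The second step needs an error of $2^{-\Theta(nt)}$, so it gives linear size only because of the first. To our knowledge, neither linear-size designs nor polynomial-size exact designs of order $t\ge4$ have been given before; the comparison is with the works cited above.

Several ingredients are borrowed. Alternating random phases in two bases is due to Nakata, Hirche, Koashi and Winter [10]. Linear-size hashing by way of a good code is due to Ishai, Kushilevitz, Ostrovsky and Sahai [11]. Our accumulator is a variant of the powering construction of small-bias spaces [12], and borrowing qubits in an unknown state goes back to [13]. Alon and Lovett [14] used representation theory to pass from almost uniform to exactly uniform distributions. Our Lemma 5 is in their spirit, and it keeps the support unchanged.

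The paper is organized as follows. Section 2 introduces moment operators, and Section 3 states the results. The circuits are described in Section 4 and analyzed in Section 5. Section 6 concludes.

## 2 Moment Operators and Phase Layers

Let $\mathcal G$ be either $U(2^n)$ (the *unitary case*) or the finite group generated by the gates $H$, $S=\mathrm{diag}(1,i)$ and $CZ$ on $n$ qubits (the *Clifford case*). For a distribution $\mu$ on $\mathcal G$, put
$$\rho_\tau(U)=U^{\otimes\tau}\otimes\bar U^{\otimes\tau},\qquad M_\tau(\mu)=\mathbb E_\mu\,\rho_\tau(U).$$
The Haar average of $\rho_\tau$ over $\mathcal G$ is the orthogonal projector $P$ onto the invariant vectors. The *error of order $\tau$* of $\mu$ is the operator norm $\|M_\tau(\mu)-P\|$. Since $M_\tau(\mu)P=PM_\tau(\mu)=P$, a product of $J$ independent samples with error $\varepsilon$ has error at most $\varepsilon^J$.

We index the standard basis of the space of $\rho_\tau$ by binary $n\times2\tau$ matrices. The columns are $x_1,\dots,x_\tau,x'_1,\dots,x'_\tau\in\mathbb F_2^n$, and there is one row for each qubit. For a subspace $T\subseteq\mathbb F_2^{2\tau}$, let $Q_T$ project onto the span of the basis vectors whose rows all lie in $T$. We use one family $\mathcal T$ of subspaces in each case.

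*Unitary case.* The family consists of
$$T_\pi=\{(r_1,\dots,r_\tau,r_{\pi(1)},\dots,r_{\pi(\tau)}):r\in\mathbb F_2^\tau\},\qquad \pi\in S_\tau .$$

*Clifford case.* For $r\in\mathbb F_2^{2\tau}$, let $q(r)$ be the weight of its first half minus the weight of its second half, modulo 4. The family consists of the *null* subspaces, on which $q$ vanishes (compare [15]). Since $q(r+r')=q(r)+q(r')+2\,r\cdot r'$, a set of rows spans a null subspace if and only if each has $q=0$ and every two are orthogonal.

Let $P_Z$ project onto the sum of the ranges of the $Q_T$, $T\in\mathcal T$. In the unitary case, a basis vector lies in this sum exactly when the $x'_j$ are a rearrangement of the $x_j$. In the Clifford case, it does so exactly when it is fixed by all $S$ and $CZ$ gates. Write $\mathsf H=\rho_\tau(H^{\otimes n})$, $Q'_T=\mathsf HQ_T\mathsf H$ and $P_X=\mathsf HP_Z\mathsf H$.

A *phase layer* is a random diagonal element of $\mathcal G$. We will build cheap layers whose moment operator is close to $P_Z$, and show that $P_ZP_X$ is close to $P$.

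## 3 Main Results

**Definition 1.** A probability distribution $\mu$ on $U(2^n)$ is an *exact $t$-design* if $M_t(\mu)$ equals the Haar average of $\rho_t$ over $U(2^n)$.

**Definition 2.** A *circuit* consists of one-qubit and two-qubit gates on the $n$ given qubits, with no ancillas or measurements. Any two qubits may interact. The *size* and *depth* of an ensemble of circuits are the maxima over its support.

**Theorem 1 (Exact Designs with Bounded Complexity).** There is an absolute constant $c>0$ such that, whenever $2\le t\le2^{cn}$, there is a finitely supported exact $t$-design on $n$ qubits with
$$\text{size } O(nt\log^2t),\qquad\text{depth } O\big(t(\log n+\log^3t)\big).$$
The implied constants are absolute. A classical algorithm samples the circuit from exactly this distribution in expected time polynomial in $n$ and $t$.

**Theorem 2 (Clifford Ensembles with Bounded Complexity).** For every fixed $t$ and all $n\ge2$, there is an ensemble of Clifford circuits of size $O(n)$ and depth $O(\log n)$ whose $t$-th moment operator equals that of the uniform distribution on the Clifford group. It can be sampled exactly in expected polynomial time.

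The Clifford group is a 3-design [3], so Theorem 2 gives exact 2-designs and 3-designs. By the lower bounds of [2], both theorems are optimal up to constant factors for fixed $t\ge2$. One consequence is that the quantum Gilbert–Varshamov bound is met by linear-size encoders. The random circuits of Brown and Fawzi [16] use $O(n\log^2n)$ gates for this purpose.

**Corollary 1.** If $1\le k<n$ and $\sum_{j=1}^{\Delta-1}\binom nj3^j\le2^{n-k}$, then there is an $[[n,k]]$ stabilizer code of distance at least $\Delta$ with a Clifford encoder of size $O(n)$ and depth $O(\log n)$.

Our circuits compute hidden variables and later erase them, so their gates are strongly correlated. The next bound shows that independent Haar-random gates cannot do the same. It follows from the standard Markov chain on Pauli operators [17], and is included for comparison.

**Theorem 3 (Lower Bound for Independent Gates).** Choose the positions of at most $s$ two-qubit gates in any manner, possibly at random. Then choose the gates independently from the Haar measure on $U(4)$. If the error of order 2 with respect to $U(2^n)$ is $\varepsilon$, then
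$$s\ \ge\ \frac n2\,\log_5\frac1{3\varepsilon+3/(4^n-1)} .$$
In particular, $\varepsilon=0$ forces $s=\Omega(n^2)$.

**Remark 1 (Weights).** Our designs are not uniform on their support. Each circuit has probability within a factor $1\pm2^{-nt}$ of its probability under the elementary ensemble of Section 4.

## 4 Circuit Construction

We use the following form of Spielman's theorem [18]. There are an integer $a$ and a constant $\delta>0$ such that, for every $k\ge2$, some linear map $G:\mathbb F_2^k\to\mathbb F_2^{ak}$ has the following properties:

- the weight of $Gv$ is at least $\delta k$ for every $v\ne0$;
- $G$ has an XOR circuit with at most $ak$ gates and depth $O(\log k)$, which can be constructed in polynomial time.

All lengths $k$ are obtained by padding with zeros. After enlarging $a$, we may assume bounded fan-out [19], and that each nonzero output has a gate of its own. The gates of this circuit are our first set of state nodes.

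Assume that $n$ exceeds a large absolute constant, and put
$$k=\Big\lfloor\frac n{3a}\Big\rfloor,\qquad h=\frac{\delta k}4,\qquad\kappa=\frac{\delta}{8a}\le\frac18 .$$

### 4.1 State nodes without ancillas

**Lemma 1.** Let $I$ and $R$ be disjoint sets of qubits with $|I|\le k$ and $|R|=ak$, and let $m\in\mathbb F_2^{ak}$. The map
$$x_R\leftarrow x_R+m\circ Gx_I ,\tag{1}$$
which leaves all other qubits unchanged, has a CNOT circuit of size $O(n)$ and depth $O(\log n)$. Here $\circ$ is the coordinatewise product, and $x_I$ is padded with zeros.

*Proof.* At least $ak$ qubits lie outside $I\cup R$. Assign one to each XOR gate, and let $z$ be their initial contents. Let $E$ be the CNOT circuit which goes through the gates in topological order and adds the operands of each gate to its qubit. By linearity, $E$ leaves $Ax_I+A'z$ on these qubits, where $Ax_I$ lists the true gate values and $A'$ is a fixed matrix.

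Apply $E$, add to $R$ the output gates selected by $m$, and apply $E^{-1}$. This adds to $x_R$ the desired vector, plus a term which depends only on $z$. Now repeat the procedure with the CNOTs controlled by $I$ deleted. This adds the same term again, and so cancels it. Since the fan-out is bounded, each level of the XOR circuit takes bounded depth. ∎

### 4.2 The spreading map

Fix disjoint sets $R,R'$ of $ak$ qubits each. Partition $R$, and separately its complement, into $O(1)$ blocks of at most $k$ qubits. The random invertible linear map $L$ consists of two steps.

1. For each block $I$ outside $R$, apply (1) with target $R$.
2. For each block $I$ inside $R$, apply (1) with target $R'$.

Each application uses an independent uniform puncturing pattern $m$. By Lemma 1, $L$ has size $O(n)$ and depth $O(\log n)$. Call a vector *heavy* if it has at least $h$ ones in $R'$.

**Lemma 2.** For every $v\ne0$, the probability that $Lv$ is not heavy is at most $2e^{-\delta k/8}$.

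*Proof.* If $v$ vanishes outside $R$, then Step 1 leaves it nonzero on $R$. Otherwise $v_I\ne0$ for some block $I$ outside $R$. Condition on the patterns of the other blocks. After Step 1, at least $\delta k$ coordinates in $R$ are independent and uniform, so they all vanish with probability at most $2^{-\delta k}$.

If the vector is nonzero on $R$, the same argument shows that Step 2 makes at least $\delta k$ coordinates in $R'$ independent and uniform. By Hoeffding's inequality, fewer than a quarter of them equal one with probability at most $e^{-\delta k/8}$. ∎

### 4.3 The phase layer

Let $\tau=2t$. Take $\xi=\lceil C_0\log_2\tau\rceil$ in the unitary case and $\xi=\lceil C_0\tau\rceil$ in the Clifford case, where $C_0$ is a large absolute constant. We assume $\xi\le h/4$. This holds in Theorem 1 if $c$ is small, and in Theorem 2 if $n$ is large in terms of $t$. Put $B=\lfloor h/(2\xi)\rfloor$, so that $h/4\le B\xi\le h/2$.

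Draw $B\xi$ positions of $R'$ uniformly without replacement, and group them in order into sets $C_1,\dots,C_B$ of size $\xi$. This is the interleaver. At every draw, a heavy vector $v$ still has at least $h/2$ ones among at most $ak$ unused positions. Hence
$$\Pr\big[v\text{ vanishes on }C_j\mid C_1,\dots,C_{j-1}\big]\le e^{-\kappa\xi}.\tag{2}$$

The phase layer is
$$D=L^{-1}\Lambda_1\cdots\Lambda_B\,L,$$
where the $\Lambda_j$ are diagonal gates on disjoint sets of qubits. Their parameters are chosen independently, as follows.

*Unitary case.* Fix disjoint sets $W_1,\dots,W_B\subseteq R$ of size $\xi$, and regard the contents $y$ of $W_j$ as an element of $\mathbb F_{2^\xi}$. Let $u\in\{0,1\}^\xi$ be the contents of $C_j$. Choose $\beta$ uniformly from the field, and $\gamma_1,\dots,\gamma_\xi$ uniformly from its nonzero elements. The *accumulator* $\Pi_j$ is the permutation
$$(u,y)\mapsto\Big(u,\ (y+\beta)\prod_{i=1}^\xi\gamma_i^{u_i}\Big).\tag{3}$$
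The gate $\Lambda_j$ applies $\Pi_j$, then $\mathrm{diag}(1,e^{i\theta})$ to each qubit of $W_j$, and then $\Pi_j^{-1}$. The angles are independent and uniform among the multiples of $2\pi/(\tau+1)$.

Multiplication by $\gamma_i$ is an invertible linear map on $\xi$ bits, and so is a product of $O(\xi^2)$ CNOTs. Adding the control $u_i$ turns these into Toffoli gates, each of which is a product of $O(1)$ two-qubit gates. Thus $\Lambda_j$ has size $O(\xi^3)$, and $D$ has size $O(n\log^2t)$ and depth $O(\log n+\log^3t)$.

*Clifford case.* The gate $\Lambda_j$ applies a uniform power of $S$ to each qubit of $C_j$. It also applies $CZ$ to each pair in $C_j$ with probability $1/2$. For fixed $t$, the layer has size $O(n)$ and depth $O(\log n)$.

A *round* is $D\,H^{\otimes n}D'H^{\otimes n}$, where $D$ and $D'$ are independent layers. The *elementary ensemble* $\mu$ is a product of $J=O(t)$ independent rounds. The value of $J$ is fixed in Section 5.4.

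## 5 Proofs of the Main Results

### 5.1 The moments of a layer

**Lemma 3.** Let $K=\mathbb E\,\rho_\tau(D)$. Then
$$\|K-P_Z\|\le2\,b\,e^{-\delta k/8}+e^{-\kappa h/8},$$
where $b=2\tau$ in the unitary case and $b=4^\tau$ in the Clifford case.

*Proof.* Both operators are diagonal, so it suffices to consider one basis vector.

*Unitary case.* Let $\nu(x)$ be the number of $j$ with $x_j=x$, minus the number with $x'_j=x$. If $\nu=0$, both entries equal 1. Suppose that $\nu\ne0$, so that the entry of $P_Z$ is 0.

Let $F_j(x)$ be the contents of $W_j$ after $\Pi_j$ is applied to $Lx$, and let $F_j(x)_i\in\{0,1\}$ be its bits. The angle on the $i$-th qubit of $W_j$ is multiplied by the integer
$$s_{j,i}=\sum_x\nu(x)F_j(x)_i\in[-\tau,\tau].$$
Averaging over the angles shows that the entry of $K$ is the probability that all the $s_{j,i}$ vanish.

Divide $\nu$ by the greatest common divisor of its values, and let $O$ be the set on which the quotient is odd. Then $1\le|O|\le2\tau$. Fix $x^*\in O$. If $s_{j,i}=0$ for all $i$, then
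$$\sum_{x\in O}F_j(x)=0\quad\text{in }\mathbb F_{2^\xi}.\tag{4}$$
By Lemma 2, except with probability $2be^{-\delta k/8}$, the vectors $L(x+x^*)$ are heavy for all $x\in O\setminus\{x^*\}$. Fix such an $L$, and condition on the choices for the first $j-1$ accumulators.

By (3), the left side of (4) is a polynomial in $\gamma_1,\dots,\gamma_\xi$ of degree at most $\xi$. By (2), except with probability $2\tau e^{-\kappa\xi}$, the control word $u$ of $x^*$ differs from that of every other point of $O$. In that event its monomial has the coefficient $y+\beta$, where $y$ is the restriction of $Lx^*$ to $W_j$. This coefficient vanishes with probability $2^{-\xi}$. By the Schwartz–Zippel lemma, (4) therefore has conditional probability at most
$$2\tau e^{-\kappa\xi}+2^{-\xi}+\frac{\xi}{2^\xi-1}\le e^{-\kappa\xi/2},$$
if $C_0$ is large. Multiplying over $j$ gives $e^{-\kappa\xi B/2}\le e^{-\kappa h/8}$.

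*Clifford case.* Let $T$ be the span of the rows. It is unchanged by $L$, which performs invertible row operations. An $S$ gate contributes the phase $i^{q(r)}$, and a $CZ$ gate contributes $(-1)^{r\cdot r'}$. The entry of $K$ is thus the probability that, for every $j$, the transformed rows in $C_j$ span a null subspace. If $T$ is null, this probability is 1.

Suppose that $T$ is not null. Each linear functional which does not vanish on $T$ gives a nonzero combination $v$ of the columns. There are at most $4^\tau$ such functionals. Except with probability $2be^{-\delta k/8}$, all the corresponding vectors $Lv$ are heavy. The transformed rows in $C_j$ span $T$ unless one of these vectors vanishes on $C_j$. By (2), this has conditional probability at most $4^\tau e^{-\kappa\xi}\le e^{-\kappa\xi/2}$. We multiply over $j$ as before. ∎

### 5.2 Alternating between two bases

The unitary case of the next lemma is a version of the main estimate of [10]. We give a proof with explicit dependence on $\tau$.

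**Lemma 4.** In the unitary case, $\|P_ZP_X-P\|\le2\tau^22^{-n/2}$ whenever $\tau^2\le2^{n/2}$. In the Clifford case, $\|P_ZP_X-P\|\le C_\tau2^{-n/2}$, where $C_\tau$ depends only on $\tau$.

*Proof.* We first show that, for all subspaces $T$ and $V$,
$$\|Q_TQ'_V\|=\left(\frac{|T\cap V^\perp|}{|V^\perp|}\right)^{n/2}.\tag{5}$$
Both projectors are $n$-th tensor powers, so we may take $n=1$. Then $Q'_V$ is the average of the translations $X^s$ over $s\in V^\perp$. The operator $Q_TX^sQ_T$ equals $X^sQ_T$ if $s\in T$, and vanishes otherwise. Hence $Q_TQ'_VQ_T$ is $|T\cap V^\perp|/|V^\perp|$ times a nonzero projector, which proves (5). We also see that $Q_T$ and $Q'_V$ commute if $V^\perp\subseteq T$.

*Unitary case.* Write $Q_\pi$ for $Q_{T_\pi}$. Since $T_\pi^\perp=T_\pi$, the product $Q'_\pi Q_\pi$ projects onto a single unit vector $\Psi_\pi$, the uniform superposition of the basis vectors in the range of $Q_\pi$. By Schur–Weyl duality, these vectors span the range of $P$. In particular, $P\le P_Z$ and $P\le P_X$. By (5),
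$$g_{\pi\sigma}:=\|Q'_\pi Q_\sigma\|=2^{-n(\tau-\mathrm{cyc}(\pi\sigma^{-1}))/2},$$
where cyc counts cycles. The matrix $(g_{\pi\sigma})$ is symmetric, and its off-diagonal row sums all equal
$$g=\prod_{j=1}^{\tau-1}\big(1+j2^{-n/2}\big)-1\le\tau^22^{-n/2}.$$

Let $u$ and $v$ be unit vectors in the ranges of $P_X-P$ and $P_Z-P$, respectively. It suffices to prove $|\langle u,v\rangle|\le2g$. Assign each basis vector in the range of $P_Z$ to one $Q_\sigma$ which fixes it. This gives an orthogonal decomposition $v=\sum_\sigma v_\sigma$ with $Q_\sigma v_\sigma=v_\sigma$. In the same way, $u=\sum_\pi u_\pi$ orthogonally, with $Q'_\pi u_\pi=u_\pi$.

For $\pi\neq\sigma$ we have $|\langle u_\pi,v_\sigma\rangle|\le g_{\pi\sigma}\|u_\pi\|\|v_\sigma\|$. For the diagonal terms, $\langle u_\pi,v_\pi\rangle=\langle u_\pi,\Psi_\pi\rangle\langle\Psi_\pi,v_\pi\rangle$. Since $v$ is orthogonal to $\Psi_\pi$,
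$$|\langle\Psi_\pi,v_\pi\rangle|=\Big|\sum_{\sigma\ne\pi}\langle\Psi_\pi,v_\sigma\rangle\Big|\le\sum_{\sigma\ne\pi}g_{\pi\sigma}\|v_\sigma\|.$$
Therefore
$$|\langle u,v\rangle|\le2\sum_{\pi\ne\sigma}g_{\pi\sigma}\|u_\pi\|\|v_\sigma\|\le2g .$$

*Clifford case.* The gates $S$ and $CZ$, together with their conjugates by $H^{\otimes n}$, generate the Clifford group up to phases, because $S(HSH)S$ is proportional to $H$. Hence $P$ projects onto the intersection of the ranges of $P_Z$ and $P_X$.

We have $Q_TQ_V=Q_{T\cap V}$, and an intersection of null subspaces is null. By inclusion–exclusion, $P_ZP_X$ is a signed sum of products $Q_TQ'_V$ with $T$ and $V$ null. The number of terms depends only on $\tau$. If $V^\perp\subseteq T$, the product is a projector whose range lies in that of $P$. Otherwise, its norm is at most $2^{-n/2}$ by (5). The claim follows from $P_ZP_X-P=(I-P)P_ZP_X$. ∎

### 5.3 Solving the moment equations exactly

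**Lemma 5.** Let $N=4^{nt}$, and let $\mu$ be a distribution on $\mathcal G$ whose error of order $2t$ is $\varepsilon\le1/(4N^4)$. Let $\mathcal F$ be the span of the entries of $\rho_t$, regarded as functions on $\mathcal G$. There is a unique $\omega\in\mathcal F$ such that
$$\mathbb E_\mu[\omega f]=\mathbb E_{\rm Haar}[f]\qquad\text{for all }f\in\mathcal F.\tag{6}$$
It is real, and $|\omega-1|\le2N^4\varepsilon$ everywhere. In particular, $\omega\mu$ is a probability distribution with the same support as $\mu$, and its error of order $t$ is zero.

*Proof.* The space $\mathcal F$ contains the constants and is closed under complex conjugation. By Schur orthogonality, it has a Haar-orthonormal basis $\varphi_1=1,\varphi_2,\dots,\varphi_p$, with $p\le N^2$. This basis consists of the functions $\sqrt{\dim\lambda}\,\lambda_{ij}$, where $\lambda$ runs over the inequivalent irreducible constituents of $\rho_t$. Since each $\lambda(U)$ is unitary, $\sum_j|\varphi_j|^2=p$ at every point.

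Each $\varphi_j$ is a matrix coefficient of $\rho_t$ between unit vectors, multiplied by at most $\sqrt N$. Moreover, $\bar\rho_t\otimes\rho_t$ is $\rho_{2t}$ with its factors reordered. The Gram matrix $\Gamma_{ij}=\mathbb E_\mu[\bar\varphi_i\varphi_j]$ therefore satisfies $|\Gamma_{ij}-\delta_{ij}|\le N\varepsilon$. Hence $\|\Gamma-I\|\le N^3\varepsilon\le\frac12$.

For $\omega=\sum_j\alpha_j\varphi_j$, condition (6) reads $\Gamma\alpha=e_1$. Its unique solution is $\alpha=\sum_{l\ge0}(I-\Gamma)^le_1$, and $\|\alpha-e_1\|\le2N^3\varepsilon$. By the Cauchy–Schwarz inequality, $|\omega-1|\le2N^3\varepsilon\sqrt p\le2N^4\varepsilon$. The function $\bar\omega$ also satisfies (6), so $\omega$ is real. Taking $f=1$ shows that $\omega\mu$ has total mass one. ∎

### 5.4 Proofs of Theorems 1 and 2

The moment operator of a round is $K\mathsf HK\mathsf H$. Its error of order $\tau=2t$ is at most
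$$2\|K-P_Z\|+\|P_ZP_X-P\|.$$
Since $k$ and $h$ are proportional to $n$, Lemmas 3 and 4 bound this by $2^{-c_1n}$ for an absolute constant $c_1>0$. In the unitary case, this holds for $2\le t\le2^{cn}$ once $c$ is small enough; note that this range forces $n\ge1/c$. In the Clifford case, it holds for $n\ge n_0(t)$. For smaller $n$ we use the uniform distribution on the Clifford group, whose size is then bounded in terms of $t$.

For a constant $C\ge1$, take $J=\lceil(C+9)t/c_1\rceil$ rounds. Then $\mu$ has error at most $2^{-(C+9)nt}$, and Lemma 5 gives a weight with
$$|\omega-1|\le2^{-Cnt}.$$
The distribution $\omega\mu$ has exactly the required moments. It is supported on the circuits of $\mu$, so the bounds on size and depth follow from Section 4.3.

It remains to sample from $\omega\mu$. We first show that $\omega(U)$ can be computed exactly in time $2^{O(nt)}J^{O(1)}$, where the constants in the exponents do not depend on $C$.

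- By the proof of Lemma 3, each entry of $K$ is an average, over $L$ and $(C_1,\dots,C_B)$, of a product $\prod_jp_j(C_j)$ of rational probabilities. There are $2^{O(n)}$ choices of $L$. Each $p_j(C_j)$ is found by enumerating at most $2^{\xi+\xi^2}=2^{O(nt)}$ parameter values. The sum over disjoint sets takes $2^{O(n)}$ steps, by recursion on the union of the sets already used.
- Matrix multiplication then gives the rational matrix $M_{2t}(\mu)=(K\mathsf HK\mathsf H)^J$. The Haar projector of order $t$ is also rational, and is obtained from the description of its range in the proof of Lemma 4.
- Writing $\omega(U)=\mathrm{tr}(A\rho_t(U))$ turns (6) into a rational linear system for $A$, of size $2^{O(nt)}$. Any solution gives $\omega(U)$ as an element of a cyclotomic field of degree $O(t)$.

The sampler draws $U$ from $\mu$, and reveals the binary digits of a uniform $\zeta\in[0,1]$ as they are needed. It accepts if $\zeta<\omega(U)/2$, and otherwise starts again. Each trial succeeds with probability $1/2$, and the output has law $\omega\mu$.

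The first $O(nt)$ digits of $\zeta$ decide a trial without any evaluation of $\omega$, except with probability $O(2^{-Cnt})$. In the exceptional event, we compute $\omega(U)$ and compare it with $\zeta$ to increasing precision. The number of further digits has a geometric tail, so the conditional expected cost is $2^{C_1nt}J^{O(1)}$, with $C_1$ independent of $C$. Choosing $C\ge C_1$ makes the overall expected time polynomial. ∎

### 5.5 Proofs of Corollary 1 and Theorem 3

*Corollary 1.* Draw $U$ from Theorem 2 with $t=2$, and encode $|\psi\rangle$ as $U(|\psi\rangle|0^{n-k}\rangle)$. For a Pauli operator $E\ne I$, the second moment determines the law of $U^\dagger EU$ up to sign. This law is therefore uniform on the $4^n-1$ non-identity Pauli operators. Exactly $2^{n+k}-2^{n-k}$ of them are nontrivial logical operators of the code with $U=I$. The expected number of nontrivial logical operators of weight below $\Delta$ is thus at most $(4^n-4^{n-k})/(4^n-1)<1$. ∎

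*Theorem 3.* Let $p_i$ be the expected sum of the squared coefficients of $X_i,Y_i,Z_i$ in the Pauli expansion of $UZ_iU^\dagger$. Each squared coefficient is a matrix coefficient of $\rho_2(U)$ between unit vectors, with Haar mean $1/(4^n-1)$. Hence $p_i\le3\varepsilon+3/(4^n-1)$.

The expected squared coefficients evolve as a Markov chain, in which each gate replaces a non-identity Pauli operator on its two qubits by a uniform one among the 15 [17]. If $d_i$ gates touch qubit $i$, the operator stays on that qubit throughout with probability $5^{-d_i}$. Since $\sum_id_i\le2s$, Jensen's inequality gives $\frac1n\sum_ip_i\ge5^{-2s/n}$. ∎

## 6 Conclusions

For every fixed order, exact unitary designs need only a bounded number of gates per qubit and logarithmic depth, and up to order three the gates can be Clifford. Circuits of independent Haar-random gates pay a factor $\log\frac1\varepsilon$ per qubit, much as Tanner graphs without state nodes do per information bit. In both settings, hidden variables remove this factor.

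Some questions remain. For growing $t$, a gap separates Theorem 1 from the counting bound $\Omega(nt/\log(nt))$ of [5]. Our constants have not been optimized, and our gates are not geometrically local. It would also be of interest to find linear-size exact designs which are uniform on their support and can be sampled in worst-case polynomial time.
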